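\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Mod}{\operatorname{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Open and discrete maps need not be quasiregular]{Open and Discrete Maps of Spheres: a Sharp Piecewise Linear Theorem and the Failure of Quasiregular Uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luisto and Prywes stated that an open and discrete map whose branch set image lies in a codimension two complex is topologically equivalent to a PL map. We give a sharp form of this statement for arbitrary manifolds. Such a map is PL for a unique polyhedral structure on its domain. This polyhedron is a PL manifold in dimensions $n\le4$, but for every $n\ge5$ the map may fail to be equivalent to a PL map of PL manifolds, and we identify the obstruction.

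We then show that without the hypothesis even the quasiregular conclusion fails. For every $n\ge3$ there is an open and discrete map $\bS^n\to\bS^n$ of degree two that is not topologically equivalent to any quasiregular map. This answers Question 28 of Heinonen and Semmes. For $n\ge4$ the branch set image of the example is piecewise linear away from one point.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{branched cover} we mean a continuous map $f$ between $n$-manifolds which takes open sets to open sets and has discrete fibers. Its \emph{branch set} $B_f$ consists of the points at which it is not a local homeomorphism. The main source of examples in analysis is Reshetnyak's theorem, by which every nonconstant \emph{quasiregular} map, that is, a continuous $W^{1,n}_{\mathrm{loc}}$ map with $\|Df\|^n\le K\det Df$ almost everywhere, is a branched cover \cite{Rickman}. A branched cover is \emph{BLD} if it changes the lengths of all paths by a bounded factor. Sense-preserving BLD maps are quasiregular \cite{MV}.

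Two maps $f$ and $g$ are \emph{topologically equivalent} if $g=\psi\circ f\circ\phi$ for some homeomorphisms $\psi$ and $\phi$. Sto\"ilow's theorem says that every branched cover of $\bS^2$ is equivalent to a rational map. Heinonen and Semmes \cite[Question 28]{HS} asked for the analogue in higher dimensions:
\begin{quote}
\emph{Is every branched cover $\bS^n\to\bS^n$, $n\ge3$, topologically equivalent to a quasiregular map?}
\end{quote}
The question reappears in \cite{HR} and in Heinonen's ICM address \cite[Problem 4]{Heinonen}; see \cite{DPT} for a recent survey.

The known positive results assume that $f(B_f)$ is tame. Church and Hemmingsen \cite{CH} treated the case in which it is flat, and Martio and Srebro \cite{MS} the polyhedral case in dimension three. Luisto and Prywes \cite[Theorems 1.1 and 1.2]{LP} stated in all dimensions that if $f(B_f)$ lies in a simplicial $(n-2)$-complex, then $f$ is locally equivalent to the cone over a piecewise linear (PL) branched cover $\bS^{n-1}\to\bS^{n-1}$, and that a self-map of $\bS^n$ with this property is equivalent to a PL branched cover.

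Our first theorem gives the sharp form of this statement. Neither compactness nor properness is assumed.

\begin{theorem}\label{thm:local}
Let $n\ge2$, let $M$ be a topological $n$-manifold, and let $N$ be a PL $n$-manifold. Let $f\colon M\to N$ be a branched cover such that $f(B_f)$ lies in a closed subpolyhedron of dimension at most $n-2$. Then $M$ has a unique structure of a polyhedron, denoted $M_f$, for which $f$ is PL. For any triangulation of $M_f$ the following are equivalent.
\begin{enumerate}[\rm(i)]
\item Every link of dimension at least two is simply connected.
\item Every link is homeomorphic to a sphere.
\item $M$ is covered by charts $\phi\colon\Omega\to M$, $\Omega\subset\R^n$, for which $f\circ\phi$ is BLD.
\end{enumerate}
These conditions hold if $f$ is locally equivalent to PL maps between domains of $\R^n$. Conversely, they imply that $M_f$ is a PL manifold, unless some link is an exotic PL $4$-sphere. If $n\le4$, they always hold and $M_f$ is a PL manifold.
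\end{theorem}

The global version shows that condition (i) is a real restriction.

\begin{theorem}\label{thm:global}
Consider branched covers $f\colon\bS^n\to\bS^n$ with $f(B_f)$ contained in an $(n-2)$-dimensional subpolyhedron.
\begin{enumerate}[\rm(a)]
\item Let $n\ne4$. There is a homeomorphism $\phi$ of $\bS^n$ for which $f\circ\phi$ is BLD if and only if {\rm(i)} holds. In that case $f$ is equivalent to a quasiregular map.
\item For every $n\ge5$ there is such a map of degree two which is not equivalent, even locally, to a PL map between PL manifolds.
\end{enumerate}
\end{theorem}

Thus Theorems 1.1 and 1.2 of \cite{LP} are false as stated for $n\ge5$. We locate the gap in Remark \ref{rem:gap}. The triangulation in Theorem \ref{thm:local} comes from Fox's theory of spreads \cite{Fox}, and the equivalence of (i) and (iii) follows the work of Siebenmann and Sullivan \cite{SS} on Lipschitz complexes.

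Our main result answers the question of Heinonen and Semmes in every dimension, with maps of the least possible degree.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there is a branched cover $f\colon\bS^n\to\bS^n$ of degree two which is not topologically equivalent to any quasiregular map.

For $n\ge4$ one can choose $f$ so that $f(B_f)=\Lambda\cup\{\infty\}$, where $\Lambda\cong\R^{n-2}$ is a closed, locally flat PL submanifold of $\R^n=\bS^n\setminus\{\infty\}$.
\end{theorem}

So for $n\ge4$ a single non-polyhedral point can rule out every quasiregular representative.

The map in Theorem \ref{thm:main} is the orbit map of an involution. A quasiregular representative would make this involution H\"older continuous. In Section \ref{sec:involutions} we show that any modulus of continuity forces the fundamental group of the complement of the fixed set to be exhausted by subgroups of controlled rank, tied together by commutator relations. In Section \ref{sec:groups} we build groups with no such exhaustion, and in Section \ref{sec:construction} we realize them.

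The closest earlier result is due to Freedman and Starbird \cite{FS}. They proved that Bing's wild reflection of $\bS^3$ has no H\"older conjugate, and that ramifying its construction defeats any prescribed modulus of continuity. We take the idea of fast ramification from them. Their proof is a three-dimensional area estimate, and the orbit space of a reflection is not a sphere. Our obstruction is algebraic and works in all dimensions. The neighboring Question 27 of \cite{HS}, in which the target is held fixed, has a negative answer due to Guo and Williams; see Zhong \cite{Zhong} for an account and for explicit examples. Zhong's explicit examples are equivalent to winding maps, so they do not bear on Question 28.

We leave two points open about polyhedral branch set images. We do not know whether Theorem \ref{thm:global}(a) holds for $n=4$. Nor do we decide whether maps violating (i) are equivalent to quasiregular maps. Maps built from double suspensions were Heinonen's candidates for a counterexample \cite{Heinonen}, and their status is tied to the quasisymmetric double suspension problem \cite[Question 12]{HS}.

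\section{Preliminaries}

Manifolds are second countable and without boundary unless we say otherwise. Every point in the domain of a branched cover $f$ has a \emph{normal neighborhood}, which is in particular a domain $U$ for which $f\colon U\to f(U)$ is proper \cite[Lemma I.4.9]{Rickman}. We write $[a,b]=aba^{-1}b^{-1}$.

\subsection{Simplicial complexes and links}

We use the terminology of \cite{RS}. Triangulations are locally finite, and $\mathring\sigma$ is the interior of a simplex $\sigma$. A triangulated space carries the length metric in which its simplices are Euclidean. Locally this metric depends only on the PL structure, up to bi-Lipschitz equivalence.

For a compact polyhedron $L$, let $cL$ be the open cone, that is, the completion of $L\times\R$ in the length element $e^t\sqrt{ds^2+dt^2}$. If a $j$-simplex $\sigma$ has link $L$, then near $\mathring\sigma$ the complex is locally bi-Lipschitz to $\R^j\times cL$, with $\sigma$ corresponding to $\R^j\times\{\text{vertex}\}$. A link in $L$ is again a link in the original complex.

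\begin{lemma}\label{lem:links}
Let $\sigma$ be a simplex in a triangulation of a topological manifold, and let $L$ be its link, of dimension $k$.
\begin{enumerate}[\rm(a)]
\item $L$ has the homology of $\bS^k$, and it is a PL sphere if $k\le2$.
\item Suppose that $k\ge2$ and that, near some point of $\mathring\sigma$, every map of the $2$-disk can be approximated by maps missing $\sigma$. Then $L$ is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows by computing local homology at a point of $\mathring\sigma$. For $k\le2$, induction shows that $L$ is a closed PL manifold, and hence a sphere.

For (b), take a small neighborhood $V\cong\R^j\times cL$ of the point. Then $V$ is contractible and $V\setminus\sigma\simeq L$. A loop in $V\setminus\sigma$ bounds a disk in $V$. A close approximation of this disk misses $\sigma$, and its boundary is homotopic to the loop in $V\setminus\sigma$.
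\end{proof}

\subsection{Manifold topology}

We use the following results.

\begin{theorem}[Poincar\'e conjecture; \cite{Smale,Newman,Freedman,MT}]\label{thm:poincare}
A closed, simply connected $k$-manifold with the homology of $\bS^k$ is homeomorphic to $\bS^k$. If it is a PL manifold and $k\ne4$, it is PL homeomorphic to $\bS^k$.
\end{theorem}

\begin{theorem}[Sullivan \cite{Sullivan}; see also \cite{TV}]\label{thm:sullivan}
Homeomorphic closed Lipschitz manifolds of dimension other than four are bi-Lipschitz homeomorphic.
\end{theorem}

\begin{theorem}[McMillan \cite{McMillan}]\label{thm:mcmillan}
If a contractible open $3$-manifold $W$ is an increasing union of handlebodies, each in the interior of the next, then $W\times\R$ is homeomorphic to $\R^4$.
\end{theorem}

\begin{theorem}[Bing's shrinking criterion; \cite{Bing,Daverman}]\label{thm:shrink}
Let $C_0\supset C_1\supset\cdots$ be compact $3$-manifolds with boundary in $\bS^3$, each in the interior of the preceding one. Suppose that for all $k$ and $\varepsilon>0$ some homeomorphism of $\bS^3$ supported in $C_k$ maps every component of some $C_l$ to a set of diameter less than $\varepsilon$. Then collapsing each component of $\bigcap_kC_k$ to a point gives a space homeomorphic to $\bS^3$.
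\end{theorem}

\subsection{The double suspension of the cover $\Sigma\to\bS^3$}\label{sec:example}

The Poincar\'e homology sphere $\Sigma$ is the double cover of $\bS^3$ branched along the $(3,5)$ torus knot $K$ \cite{KS}. Make the projection $p\colon\Sigma\to\bS^3$ simplicial, and for $n\ge5$ form the join
\begin{equation}\label{eq:example}
f=p*\id\colon\Sigma*\bS^{n-4}\to\bS^3*\bS^{n-4}=\bS^n.
\end{equation}
By the double suspension theorem of Cannon and Edwards \cite{Cannon,Edwards}, the domain is homeomorphic to $\bS^n$. So $f$ is a branched cover $\bS^n\to\bS^n$ of degree two, and $f(B_f)=K*\bS^{n-4}$ is a subcomplex of dimension $n-2$. In the domain, each top simplex of $\bS^{n-4}$ has link $\Sigma$, whose fundamental group has order $120$.

\section{Lifting a triangulation}

In this section $f\colon M\to N$ is as in Theorem \ref{thm:local}, and $P$ is a closed subpolyhedron of dimension at most $n-2$ containing $f(B_f)$. The next lemma is essentially Fox's \cite{Fox}. We include a direct proof.

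\begin{lemma}\label{lem:lift}
Suppose that $f$ is proper, and let $T$ be a triangulation of $N$ with $P$ as a subcomplex. Then $M$ has a triangulation for which $f$ is a simplicial map to the barycentric subdivision of $T$, injective on each simplex.
\end{lemma}

\begin{proof}
Over $N\setminus P$ the map $f$ is a covering. Since $f$ is closed and has finite fibers, $\dim f^{-1}(P)\le n-2$. Hence $f^{-1}(P)$ is nowhere dense and separates no domain; see \cite{HW} for both facts. So for every open $V\subset N$, the components of $f^{-1}(V)$ correspond bijectively to those of $f^{-1}(V\setminus P)$.

Let $\St\sigma$ be the open star of a simplex $\sigma\in T$, and let $y\in\mathring\sigma$. The homothety with center $y$ and ratio $t\in(0,1]$ maps each open simplex of $\St\sigma$ into itself. It carries $\St\sigma$ onto a neighborhood $V_t$ of $y$, and the inclusion $V_t\setminus P\subset\St\sigma\setminus P$ is a homotopy equivalence. Thus each component of $f^{-1}(\St\sigma)$ contains exactly one component of $f^{-1}(V_t)$. As $f$ is open and proper, a component of $f^{-1}(V_t)$ maps onto $V_t$, and for small $t$ it contains only one preimage of $y$. We conclude that
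\begin{equation}\label{eq:one}
\text{each component of $f^{-1}(\St\sigma)$ contains exactly one preimage of each $y\in\mathring\sigma$.}
\end{equation}

Fix such a component $C$. For a face $\tau$ of $\sigma$, let $C_\tau$ be the component of $f^{-1}(\St\tau)$ containing $C$. Define $s\colon\sigma\to M$ by sending $y\in\mathring\tau$ to its preimage in $C_\tau$. If $y_i\to y\in\mathring\tau$ in $\sigma$, then $s(y_i)\in C_\tau$ for large $i$. Since $C_\tau$ is closed in $f^{-1}(\St\tau)$, properness and \eqref{eq:one} give $s(y_i)\to s(y)$. So $s$ is an embedding with $f\circ s=\id$.

The restriction of such a lift to a face is again such a lift. The open cells $s(\mathring\sigma)$ partition $M$, and the family is locally finite. Hence they form a regular cell complex, and its barycentric subdivision is the required triangulation.
\end{proof}

\begin{proposition}\label{prop:structure}
The manifold $M$ has a unique polyhedral structure $M_f$ for which $f$ is PL. With the pulled back metric on $M_f$, the map $f$ preserves the length of every path.
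\end{proposition}

\begin{proof}
Lemma \ref{lem:lift} triangulates every normal neighborhood $U$. We claim that a continuous map $u$ from a compact polyhedron to $U$ is PL if and only if $f\circ u$ is PL. One implication is clear. For the other, subdivide so that $f\circ u$ maps each simplex linearly into a simplex of $T$. By connectedness, $u$ sends each open simplex into a single cell $s(\mathring\sigma)$. On the closed simplex we then have $u=s\circ f\circ u$, which is PL.

The criterion does not mention $U$, so the local structures agree on overlaps and define $M_f$. It also shows that the identity from any other such structure to $M_f$ is a PL homeomorphism.

Finally, $d(f(x),f(x'))=d(x,x')$ whenever $x'$ is close enough to a given $x$. Every partition of a path has a refinement in which consecutive points satisfy this equality. Hence lengths are preserved.
\end{proof}

\section{Links and cone mappings}

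After subdivision, $f$ is near each point the cone over a simplicial map between vertex links. It remains to decide when the links are spheres.

\begin{lemma}\label{lem:necessary}
Let $\sigma$ be a simplex of $M_f$ of dimension at most $n-3$, and let $x\in\mathring\sigma$. If $f$ is equivalent near $x$ to a PL map between domains of $\R^n$, then the link of $\sigma$ is simply connected.
\end{lemma}

\begin{proof}
If some point of $\mathring\sigma$ is not in $B_f$, then $M_f$ is a PL manifold near that point and the link is a sphere. So assume that $\mathring\sigma\subset B_f$.

Write $f=\psi\circ g\circ\phi$ near $x$, and triangulate the domain of $g$ so that $g$ is linear on simplices. Since $g$ is discrete, it is injective on each simplex. Since it is open, it does not fold along any $(n-1)$-simplex. Thus $B_g$ lies in the $(n-2)$-skeleton $S$. Near $\phi(x)$, the set $Z=\phi(\sigma)$ is therefore a closed subset of $S$ of topological dimension at most $n-3$.

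A disk in general position meets $S$ in finitely many points, transversely and in the interiors of $(n-2)$-simplices. The set $Z$ is nowhere dense in these simplices, so a small move near each intersection point takes the disk off $Z$. Now apply Lemma \ref{lem:links}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Proposition \ref{prop:structure} gives $M_f$.

Clearly (ii) implies (i). Assume (i), and argue by induction on the dimension of a link $L$. The links in $L$ are spheres, so $L$ is a closed topological manifold. By Lemma \ref{lem:links}(a) and Theorem \ref{thm:poincare} it is a sphere. This proves (ii). The same induction in the PL category shows that links of dimension at most three are PL spheres, and that all links are PL spheres provided those of dimension four are. In the latter case $M_f$ is a PL manifold.

By Proposition \ref{prop:structure}, condition (iii) says exactly that $M_f$ is locally bi-Lipschitz to $\R^n$. Assume this. A simplex of dimension at most $n-3$ appears in a chart as a Lipschitz image of a subset of $\R^{n-3}$. Almost every translate of a PL $2$-disk misses such a set, so Lemma \ref{lem:links}(b) gives (i).

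Next assume (i) and (ii). To prove (iii), we show by induction on $k$ that the cone $cL$ over each $k$-dimensional link is bi-Lipschitz to $\R^{k+1}$. For $k\le3$ this holds because $L$ is a PL sphere. Let $k\ge4$. By induction $L$ is a Lipschitz manifold, and it is homeomorphic to $\bS^k$. Theorem \ref{thm:sullivan} gives a bi-Lipschitz homeomorphism $L\times\bS^1\to\bS^k\times\bS^1$. Its lift $L\times\R\to\bS^k\times\R$ commutes with the deck translations, after a reflection of $\R$ if necessary. So the lift changes the coordinate $t$ by a bounded amount, and it remains bi-Lipschitz when both length elements are multiplied by $e^t$. It extends to the required map $cL\to\R^{k+1}$.

Lemma \ref{lem:necessary} shows that local equivalence to PL maps implies (i). Finally, let $n\le4$. Links of dimension at most two are PL spheres, and a link of dimension three is the link of a vertex. Disks in a $4$-manifold can be moved off a point, so Lemma \ref{lem:links}(b) gives (i). There are no links of dimension four, and hence $M_f$ is a PL manifold.
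\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
If $f\circ\phi$ is BLD, then (iii) holds, and so does (i). Conversely, if (i) holds, then $M_f$ is a Lipschitz manifold homeomorphic to $\bS^n$. For $n\ne4$, Theorem \ref{thm:sullivan} gives a bi-Lipschitz homeomorphism $\phi\colon\bS^n\to M_f$, and $f\circ\phi$ is BLD. After composing with a reflection if necessary, it is sense-preserving and so quasiregular.

For (b), take the map \eqref{eq:example}. By uniqueness, $M_f=\Sigma*\bS^{n-4}$. Lemma \ref{lem:necessary} shows that $f$ is not locally equivalent to a PL map at any interior point of a top simplex of $\bS^{n-4}$.
\end{proof}

\begin{remark}\label{rem:gap}
The argument of \cite{LP} breaks down in the lemma computing the homology of lower dimensional normal domains (Lemma 3.8 of the arXiv text). There a homotopy is made transverse to a submanifold which is only known to be topologically embedded. For the map \eqref{eq:example} this submanifold is a piece of the wild sphere $\bS^{n-4}$, and disks cannot be moved off it.
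\end{remark}

\section{Homological properties of involutions}\label{sec:involutions}

From now on $n\ge3$. We first pass from maps to involutions.

\begin{lemma}\label{lem:holder}
Let $g\colon\bS^n\to\bS^n$ be a nonconstant quasiregular map, and let $\iota$ be an involution of $\bS^n$ with $g\circ\iota=g$. Then $\iota$ is H\"older continuous.
\end{lemma}

\begin{proof}
For every path family $\Gamma$, the $K_O$-inequality and Poletski\u\i's inequality \cite[Theorems II.2.4 and II.8.1]{Rickman} give
\[
\Mod(\iota\Gamma)\le C\Mod(g\iota\Gamma)=C\Mod(g\Gamma)\le C'\Mod(\Gamma).
\]
Here $\Mod$ is the conformal modulus, and the constants depend only on the degree and dilatation of $g$. Since $\iota=\iota^{-1}$, the reverse inequality holds too. So $\iota$ is quasiconformal, and hence H\"older continuous.
\end{proof}

Fix an increasing function $\omega\colon(0,\infty)\to(0,\infty)$ with $\omega(t)\to0$ as $t\to0$. We call $\iota$ \emph{$\omega$-continuous} if $d(\iota x,\iota y)\le\omega(d(x,y))$ whenever $d(x,y)$ is small enough. For $\omega(t)=1/\log(2+1/t)$, every H\"older map is $\omega$-continuous.

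Call an involution $\iota$ of $\bS^n$ \emph{admissible} if it preserves orientation, its fixed set $F$ is nonempty, and $U=\bS^n\setminus F$ is nonempty and connected. Put
\[
G(\iota)=\pi_1(U/\iota),\qquad G^+(\iota)=\pi_1(U).
\]
Then $G^+(\iota)$ is a subgroup of index two in $G(\iota)$. Up to isomorphism this pair of groups depends only on the topological conjugacy class of $\iota$.

\begin{proposition}\label{prop:tower}
There are integers $\nu_0,\nu_1,\dots$, depending only on $n$ and $\omega$, with the following property. Let $\iota$ be admissible and $\omega$-continuous, and let $m\in G(\iota)\setminus G^+(\iota)$. Then for some $j_0$ there are subgroups $\Pi_{j_0}\le\Pi_{j_0+1}\le\cdots$ with union $G^+(\iota)$ such that $\Pi_j$ is generated by at most $\nu_j$ elements and
\begin{equation}\label{eq:tower}
[m,\gamma]\in[\Pi_{j+1},\Pi_{j+1}]\qquad\text{for all }\gamma\in\Pi_j.
\end{equation}
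\end{proposition}

\begin{proof}
Let $\delta_0=1$, and choose $\delta_{j+1}>0$ so that
\[
\eta_j:=4\delta_{j+1}+\omega(2\delta_{j+1})<\delta_j.
\]
Fix a triangulation $T_j$ of $\bS^n$ of mesh at most $\delta_j$, and let $\nu_j$ be its number of edges. These choices do not depend on $\iota$.

Let $K_j$ be the union of the closed simplices of $T_j$ at distance at least $\delta_j$ from $F$. Then
\[
\{x:\dist(x,F)\ge2\delta_j\}\subset K_j\subset\{x:\dist(x,F)\ge\delta_j\},
\]
so the sets $K_j$ increase and their interiors exhaust $U$. Let $b\in U$ be the base point, and lift $m$ to a path $\alpha$ from $b$ to $\iota b$. Choose $j_0$ so that $\alpha\subset K_{j_0}$ and the continuity estimate holds at distances up to $2\delta_{j_0}$. For $j\ge j_0$, let $\Pi_j$ be the image of $\pi_1(K_j,b)$ in $\pi_1(U,b)$. Only \eqref{eq:tower} remains to be proved.

Consider the compact sets
\[
A=\{x:\dist(x,F)\le2\delta_{j+1}\},\qquad A'=\{x:\dist(x,F)\le\eta_j\}.
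\]
If $x\in A$ and $y\in F$ is a nearest point, then
\[
d(x,\iota x)\le d(x,y)+d(\iota y,\iota x)\le2\delta_{j+1}+\omega(2\delta_{j+1}).
\]
So the short geodesic from $x$ to $\iota x$ lies in $A'$. Hence the inclusion $i\colon A\to A'$ is homotopic to $\iota|_A\colon A\to A'$.

Let $\gamma$ be a loop in $K_j$ based at $b$. It misses $A'$, so both $\gamma$ and $\iota\gamma$ miss $A$. Alexander duality $H_1(\bS^n\setminus A)\cong\check H^{n-2}(A)$ is natural under inclusions of compact sets and under orientation-preserving homeomorphisms of $\bS^n$. Let $\xi\in\check H^{n-2}(A')$ be dual to $\gamma$. Then the classes of $\gamma$ and $\iota\gamma$ in $H_1(\bS^n\setminus A)$ are dual to $i^*\xi$ and $(\iota|_A)^*\xi$. These are equal, so $\gamma$ and $\iota\gamma$ are homologous in $\bS^n\setminus A\subset K_{j+1}$.

The loop $\alpha\cdot\iota\gamma\cdot\alpha^{-1}\cdot\gamma^{-1}$ is therefore null-homologous in $K_{j+1}$. By the Hurewicz theorem it lies in the commutator subgroup of $\pi_1(K_{j+1},b)$. It represents $[m,\gamma]$.
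\end{proof}

\section{Subgroups of small rank}\label{sec:groups}

Given positive integers $L_0,L_1,\dots$, we define two groups, said to be of type I and type II. Each is a direct limit of free groups $E_k$ with finite bases $\{m\}\cup X_k$.

Start with $X_0=\{v\}$. For each $x\in X_k$ and $1\le j\le L_k$ take a new letter $y_{x,j}$. In type I take a further new letter $z_{x,j}$. In type II put $z_{x,j}=m^2$. Let $X_{k+1}$ be the set of new letters, and define $e_k\colon E_k\to E_{k+1}$ by
\begin{equation}\label{eq:bond}
e_k(m)=m,\qquad e_k(x)=\prod_{j=1}^{L_k}[y_{x,j},z_{x,j}].
\end{equation}
Let $G$ be the direct limit. The exponent sum of $m$ defines a homomorphism $\ell\colon G\to\Z$, and we put $G^+=\ell^{-1}(2\Z)$.

The first lemma uses the core graphs of Stallings \cite{Stallings}. It is in the spirit of lower bounds for the primitivity rank of a word \cite{Puder}.

\begin{lemma}\label{lem:retract}
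Let $L_k\ge6N$, and let $H\le E_{k+1}$ contain $e_k(E_k)$ and be generated by at most $N$ elements. Then there is a homomorphism $r\colon H\to E_k$ with $r\circ e_k=\id$ and $\ell\circ r=\ell$.
\end{lemma}

\begin{proof}
Let $Y$ be the core graph of $H$. It is a finite based graph with $\pi_1(Y)=H$, its oriented edges are labeled by the basis of $E_{k+1}$, and each reduced word in $H$ is read along a loop at the base point. Since $m\in H$, every vertex has valence at least two. The sum of $(\text{valence}-2)$ over all vertices is $2\rk H-2$. Therefore fewer than $6N$ edges have an endpoint of valence at least three.

Fix $x\in X_k$. By this count there is an index $j$ such that no edge labeled $y=y_{x,j}$ has such an endpoint. The loop reading $e_k(x)$ crosses edges labeled $y$ exactly twice, namely in the subword $yz_{x,j}y^{-1}$. Suppose that it crossed the same edge both times. Then $z_{x,j}$ would be read along a closed path at the terminal vertex of that edge, and this vertex would have valence at least three. So the two edges are distinct. Call the first one $\epsilon_x$. It is crossed exactly once by the loop of $e_k(x)$, and not at all by the loops of $m$ or of $e_k(x')$ for $x'\ne x$.

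Assign the element $m\in E_k$ to each edge labeled $m$, the element $x$ to $\epsilon_x$, and the identity to every other edge. Multiplying along loops defines $r\colon H\to E_k$, and clearly $\ell\circ r=\ell$ and $r(m)=m$. In the word $e_k(x)$ the exponent sum of $m$ is zero both before and after the crossing of $\epsilon_x$. Hence $r(e_k(x))=x$.
\end{proof}

In particular $e_k$ is injective if $L_k\ge6\rk E_k$. The second lemma says that inside a fixed free group the relation \eqref{eq:tower} can be iterated only finitely often.

\begin{lemma}\label{lem:depth}
Let $E$ be free on a finite set $\{m\}\cup X$, let $\ell$ be the exponent sum of $m$, and let $1\ne v\in\ker\ell$. There is an integer $s\ge0$ for which there are no subgroups $P_0,\dots,P_s$ of $\ell^{-1}(2\Z)$ satisfying $v\in P_0$ and
\[
[m,\gamma]\in[P_{j+1},P_{j+1}]\qquad\text{for all }\gamma\in P_j,\ 0\le j<s.
\]
\end{lemma}

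\begin{proof}
Let $C_x$, $x\in X$, be distinct conjugates of
$\left(\begin{smallmatrix}1&3\\3&10\end{smallmatrix}\right)$
by integer translations. They are congruent to $I$ modulo $3$. They act on $\R\cup\{\infty\}$ as hyperbolic maps, whose fixed points are irrational and pairwise distinct. By the ping-pong lemma, for a large odd $t$ the assignment
\[
\rho(m)=\begin{pmatrix}2^t&0\\0&1\end{pmatrix},\qquad\rho(x)=C_x^t
\]
defines an injective homomorphism $\rho\colon E\to GL_2(\Z[1/2])$. Since $v$ does not commute with $m$, the matrix $\rho(v)$ is not diagonal.

For $a\ge1$, let $\Delta_a$ be the group of matrices congruent to $I$ modulo $3$ whose off-diagonal entries are divisible by $3^a$. As $2^t\equiv-1\pmod3$, we have $\rho(\ell^{-1}(2\Z))\subset\Delta_1$. An element of $\Delta_a$ has the form $I+3D+3^aO$ with $D$ diagonal. Any two such matrices commute modulo $3^{a+1}$. So every element of $[\Delta_a,\Delta_a]$ is congruent to $I$ modulo $3^{a+1}$.

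Suppose that the subgroups $P_j$ exist and that $\rho(P_{j+1})\subset\Delta_a$. For $\gamma\in P_j$, the matrix $\rho(\gamma)$ then commutes with $\rho(m)$ modulo $3^{a+1}$. Since $2^t-1$ is prime to $3$, this gives $\rho(\gamma)\in\Delta_{a+1}$. Starting from $\rho(P_s)\subset\Delta_1$, we obtain $\rho(v)\in\Delta_{s+1}$. This is false for large $s$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Fix $n\ge3$, a modulus $\omega$, and one of the two types. The integers $L_k$ can be chosen so that no admissible involution $\iota$ of $\bS^n$ with $(G(\iota),G^+(\iota))\cong(G,G^+)$ is $\omega$-continuous.
\end{proposition}

\begin{proof}
Take the numbers $\nu_j$ from Proposition \ref{prop:tower}, and put $N_{-1}=0$. Suppose that $E_0\le\dots\le E_k$ have been constructed, with injective bonding maps. Let $s_k$ be given by Lemma \ref{lem:depth} for $v\in E_k$, and put
\[
N_k=N_{k-1}+\rk E_k+\nu_{k+s_k},\qquad L_k=6N_k.
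\]
This defines $E_{k+1}$, and $e_k$ is injective by Lemma \ref{lem:retract}. We regard all the $E_k$ as subgroups of $G$.

We claim that every subgroup $H$ with $E_k\le H\le G$ that is generated by at most $N_k$ elements has a retraction onto $E_k$ preserving $\ell$. We have $H\le E_l$ for some $l>k$, and we use induction on $l-k$. The case $l=k+1$ is Lemma \ref{lem:retract}. If $l>k+1$, then $\langle H,E_{k+1}\rangle\le E_l$ is generated by at most $N_{k+1}$ elements, so by induction it retracts onto $E_{k+1}$. The image of $H$ contains $E_k$ and is generated by at most $N_k$ elements. By Lemma \ref{lem:retract} it retracts onto $E_k$. Both retractions preserve $\ell$, and the claim follows.

Now suppose that $\iota$ is $\omega$-continuous. Identify $G(\iota)$ with $G$, and let $\Pi_j$ be the subgroups given by Proposition \ref{prop:tower} for the element $m$. Choose $k\ge j_0$ with $v\in\Pi_k$. The group $H=\langle E_k,\Pi_{k+s_k}\rangle$ is generated by at most $N_k$ elements, so there is a retraction $r\colon H\to E_k$ preserving $\ell$. It fixes $m$ and $v$. By \eqref{eq:tower}, the subgroups $P_j=r(\Pi_{k+j})$, $0\le j\le s_k$, contradict the choice of $s_k$.
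\end{proof}

\section{Construction of the non-quasiregular maps}\label{sec:construction}

We now realize the groups of Section \ref{sec:groups}, for arbitrary $L_k$, by involutions whose orbit spaces are spheres.

\subsection{Dimensions four and higher}

Here we use a contractible open $3$-manifold which is a double branched cover of $\R^3$. Whitehead's manifold is known to arise in this way \cite{Montesinos}.

\begin{proposition}\label{prop:high}
Let $n\ge4$ and let $G$ be of type II. There is an admissible involution $\iota$ of $\bS^n$ with $(G(\iota),G^+(\iota))\cong(G,G^+)$ and $\bS^n/\iota\cong\bS^n$. The image of its fixed set is $(\lambda\times\R^{n-3})\cup\{\infty\}$, where $\lambda$ is a properly embedded PL line in $\R^3$.
\end{proposition}

\begin{proof}
Let $B_k$ be a PL $3$-ball containing a trivial tangle $\tau_k$ of oriented arcs indexed by $\{m\}\cup X_k$. We view $B_k$ as a regular neighborhood of a star-shaped tree, with one arc passing through the tip of each leg. The group $F_k=\pi_1(B_k\setminus\tau_k)$ is free on the meridians $a_m$ and $a_x$, $x\in X_k$, which are joined to the center along the legs. Define homomorphisms
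\[
\begin{aligned}
p_k&\colon F_k\to E_k,& a_m&\mapsto m,& a_x&\mapsto xmx^{-1},\\
q_k&\colon E_k\to F_{k+1},& m&\mapsto a_m,& x&\mapsto\prod_{j=1}^{L_k}\bigl(a_{y_{x,j}}^2a_m^{-2}\bigr).
\end{aligned}
\]
Then $p_{k+1}\circ q_k=e_k$. Hence the direct limit of the groups $F_k$ under the maps $q_k\circ p_k$ is $G$, and $\ell=1$ on every meridian.

The map $q_k\circ p_k$ sends each basis element of $F_k$ to a conjugate of $a_m$. Represent these conjugates by small circles around the arc of $\tau_{k+1}$ indexed by $m$, joined to the base point by paths. By general position we may take the paths to be the legs of an embedded star in the interior of $B_{k+1}$, which meets $\tau_{k+1}$ only at its tips. A regular neighborhood of this star is a copy of $(B_k,\tau_k)$. We obtain a PL embedding of $B_k$ in the interior of $B_{k+1}$ which induces $q_k\circ p_k$ and satisfies $B_k\cap\tau_{k+1}=\tau_k$.

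The union of the balls $B_k$ is PL homeomorphic to $\R^3$. The set $\lambda=\bigcup_k\tau_k$ is closed, because $\lambda\cap B_k=\tau_k$. It is a line, because $\tau_k$ lies in the interior of a single arc of $\tau_{k+1}$. By construction $\pi_1(\R^3\setminus\lambda)\cong G$.

Let $W\to\R^3$ be the double cover branched along $\lambda$, which corresponds to $G^+$. The preimage $V_k$ of $B_k$ is a handlebody. Its fundamental group consists of the words of even length in the quotient of $F_k$ by the squares of the meridians. Modulo these squares we have $q_k(x)=1$ for all $x\in X_k$, so every basis element of $F_k$ is sent to the same element $a_m$ of order two. Thus $\pi_1(V_k)\to\pi_1(V_{k+1})$ is trivial. Since handlebodies are aspherical, $V_k$ is null-homotopic in $V_{k+1}$. So $W$ is contractible, and $W\times\R^{n-3}\cong\R^n$ by Theorem \ref{thm:mcmillan}.

The deck transformation of $W\times\R^{n-3}\to\R^3\times\R^{n-3}$ extends to the one-point compactification. This extension is the required involution.
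\end{proof}

\subsection{Dimension three}

Here we use a ramified version of the wild rotation of Montgomery and Zippin \cite{MZ}.

\begin{proposition}\label{prop:three}
Let $G$ be of type I. There is an admissible involution $\iota$ of $\bS^3$ with $(G(\iota),G^+(\iota))\cong(G,G^+)$ and $\bS^3/\iota\cong\bS^3$.
\end{proposition}

\begin{proof}
Let $\theta$ be the half-turn of $\bS^3$ about a great circle $\Gamma$, and let $B$ be a closed hemisphere with $\Gamma\subset\partial B$. Then $\theta$ exchanges $B$ with the opposite hemisphere and acts on $\partial B$ as the reflection in $\Gamma$.

A \emph{handle} is a smooth solid cylinder $Q=D\times[0,1]$ in $B$ which meets $\partial B$ exactly in its two ends, and such that $\theta$ acts on each end as the reflection of the disk $D$ in its horizontal diameter. Then $\hat Q=Q\cup\theta Q$ is an invariant solid torus, and $\hat Q/\theta$ is a tame $3$-ball.

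Start with one unknotted handle at level $0$. Inside a handle $Q$ of level $k$, choose $L_k$ disjoint round disks $D_j$ in the interior of $D$, centered on the horizontal diameter. In each $D_j\times[0,1]$ place two disjoint U-shaped handles, one with both ends in $D_j\times\{0\}$ and the other with both ends in $D_j\times\{1\}$. Hook them together once, as in Alexander's horned sphere. These are the \emph{daughters} of $Q$, and they have level $k+1$. In $\hat Q$ each pair of daughters gives a closed chain of two solid tori with two clasps. Each of the two tori runs along $\hat Q$ from one clasp to the other and back.

Choose the handles so that the diameters of their ends tend to zero with the level. Let $Z$ be the set of points that lie in a handle of every level. Then $Z\cap\partial B\subset\Gamma$. Let $S$ be obtained from $\bS^3$ by collapsing each component of $\hat Z=Z\cup\theta Z$ to a point. Each component is a nested intersection of invariant solid tori. So $\theta$ induces an involution $\iota$ of $S$, whose fixed set is the image of $\Gamma\cup\hat Z$.

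\emph{The orbit space is a sphere.}
The space $S/\iota$ is obtained from $\bS^3/\theta\cong\bS^3$ by collapsing the nested intersections of the balls $\hat Q/\theta$. A radial homeomorphism supported in such a ball makes all its daughters as small as we wish. Theorem \ref{thm:shrink} gives $S/\iota\cong\bS^3$.

\emph{The space $S$ is a sphere.}
This is Bing's argument \cite{Bing}. We recall it to show that neither the number of pairs nor their twisting matters. Let $A_0$ and $A_1$ be disjoint closed sets in $\bS^3$. Say that a solid torus has \emph{index at most $q$} if $2q$ disjoint meridian disks cut it into closed chambers which alternately miss $A_0$ and $A_1$. Index $0$ means that it misses one of the two sets.

A thin tube about the core of $\hat Q$ has finite index, and a homeomorphism supported in $\hat Q$ pushes all the daughters into it. Suppose that this tube has index at most $q\ge1$. Each of the $2q$ disks has a neighborhood missing $A_0\cup A_1$. Slide and stretch the daughters along the tube until the two clasps of every pair lie in such neighborhoods of two opposite disks. Each daughter then crosses only $q-1$ of the other disks, twice each, and so it has index at most $q-1$. Repeat this move inside the daughters. After $q$ levels, no descendant of $\hat Q$ meets both $A_0$ and $A_1$.

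Given $\varepsilon>0$, choose finitely many pairs $(A_0,A_1)$ such that every set of diameter at least $\varepsilon$ meets both members of some pair. Treat the pairs one after another, each time working inside the solid tori already obtained. The result is a homeomorphism supported in $\hat Q$ which gives all descendants of some level diameter less than $\varepsilon$. By Theorem \ref{thm:shrink}, $S\cong\bS^3$.

\emph{The group.}
The complement of a hooked pair in $D_j\times[0,1]$ has free fundamental group on meridians $y,z$ of the two handles, and $\partial D_j$ represents $[y,z]$; see \cite[Example 2B.2]{Hatcher}. So the complement of all the daughters in $Q$ has free fundamental group on their meridians, and $\partial D$ represents the product of the $L_k$ commutators. By van Kampen's theorem and induction, the complement in $B$ of the handles of level $k$ has free fundamental group on $X_k$, and the inclusions induce the maps \eqref{eq:bond}. Thus $\pi_1(B\setminus Z)$ is the direct limit of these free groups.

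The complement of the fixed set of $\iota$ is $U=\bS^3\setminus(\Gamma\cup\hat Z)$, and on it $\iota$ agrees with $\theta$. The quotient $U/\iota$ is obtained from $B\setminus(\Gamma\cup Z)$ by gluing the two open disks of $\partial B\setminus\Gamma$ to each other. Hence
\[
G(\iota)\cong\pi_1(B\setminus Z)*\langle m\rangle\cong G,
\]
where $m$ crosses the glued disk once. A loop lifts to a loop in $U$ exactly when it crosses this disk an even number of times. So $U$ is connected and $G^+(\iota)$ corresponds to $G^+$. Finally, $\iota$ preserves orientation because $\theta$ does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega(t)=1/\log(2+1/t)$. Use type I if $n=3$ and type II if $n\ge4$, and choose the integers $L_k$ by Proposition \ref{prop:obstruction}. Let $\iota$ be the involution of Proposition \ref{prop:three} or \ref{prop:high}, and let
\[
f\colon\bS^n\to\bS^n/\iota\cong\bS^n
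\]
be its orbit map. This map is open and discrete, and it has degree two for a suitable orientation of the target. For $n\ge4$ we have $f(B_f)=\Lambda\cup\{\infty\}$ with $\Lambda=\lambda\times\R^{n-3}$.

Suppose that $g=\psi\circ f\circ\phi$ is quasiregular for some homeomorphisms $\psi$ and $\phi$. The involution $\iota'=\phi^{-1}\circ\iota\circ\phi$ satisfies $g\circ\iota'=g$. By Lemma \ref{lem:holder} it is H\"older continuous, and hence $\omega$-continuous. But $\iota'$ is admissible and has the same pair of groups as $\iota$. This contradicts Proposition \ref{prop:obstruction}.
\end{proof}

\begin{remark}
The proof gives more. First, for any prescribed modulus $\omega$ and any $n\ge3$, it yields an involution of $\bS^n$ with orbit space $\bS^n$ and no $\omega$-continuous conjugate. Second, Lemma \ref{lem:holder} applies equally to $h\circ f$ for any branched cover $h\colon\bS^n\to\bS^n$. So there are counterexamples of every even degree.
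\end{remark}

\end{document}
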